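\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eul}{\mathbf{e}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\hl}{\mathrm{H}^{\ell}}
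\newcommand{\hh}{\mathrm{H}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\se}{\subseteq}
\newcommand{\fhi}{\varphi}
\newcommand{\lra}{\longrightarrow}

\title[Frobenius and bounded cohomology of linear groups]{Frobenius and the bounded cohomology\\ of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field of positive characteristic, the bounded cohomology of the discrete group $\GL_n$ vanishes up to degree $5n/3$, and up to degree $2n$ if the field is algebraically closed. We also obtain vanishing theorems for other classical groups and for arithmetic groups of any dimension. The proofs rest on the Frobenius endomorphism and on a duplication formula which rules out bounded polylogarithms.
\end{abstract}

\maketitle

\section{Introduction}

In the following theorem, the groups carry no topology and the field need not be local, global or finitely generated.

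\begin{ithm}[General linear groups]\label{ithm:GL}~\\
Let $F$ be any field of positive characteristic. Then $\hb^q(\GL_n(F))=0$ for all $0<q\leq 5n/3$.

If $F$ contains the dyadic roots of unity, then this holds for all $0<q\leq 2n$.
\end{ithm}

\noindent
Here $\hb$ is bounded cohomology with real coefficients. We say that $F$ \textbf{contains the dyadic roots of unity} if $X^{2^m}-1$ splits in $F$ for every $m$. This is the case for all algebraically closed fields and for all fields of characteristic two. The theorem passes to $\PGL_n(F)$, and hence to $\SL_n(F)$ when $F$ is algebraically closed; the range then exceeds twice the rank. For other classical groups, we obtain the following.

\begin{ithm}[Classical groups]\label{ithm:classical}~\\
Let $F$ be any field of positive characteristic and let $G$ be one of
\[
\SL_n(F),\qquad \Sp_{2n}(F),\qquad \OO_{n,n}(F),\qquad \UU_{n,n}(F),
\]
the last with respect to any non-trivial involution of $F$.

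Then $\hb^q(G)=0$ for all $0<q<n$.
\end{ithm}

\noindent
The hypothesis on the characteristic cannot be dropped: the Borel class shows that $\hb^3(\GL_n(\CC))\neq 0$ for all $n\geq 2$, see~\cite{BBI}.

\subsection*{Motivations}
Monod~\cite{Flatmates} proved that algebraic groups over non-Archimedean local fields have no \emph{continuous} bounded cohomology, extending the rank one case obtained with Bucher~\cite{BM}. Combining this with~\cite{MonodVT}, he deduced that $S$-arithmetic groups in positive characteristic have no bounded cohomology below twice their $S$-rank. These results suggest that the bounded cohomology of sufficiently large linear groups has an Archimedean origin. If so, it should disappear over \emph{every} field of positive characteristic.

The route through lattices in locally compact groups stops at global fields. It gives no access to
\[
F=\FF_p(x,y),\qquad F=\overline{\FF_p(x_1,\ldots,x_d)},\qquad\text{or}\qquad F=\FF_p((t))\ \text{without its topology}.
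\]
For such fields, the closest earlier result is the stability theorem of Kastenholz--Sroka~\cite{KS}. It shows that $\hb^q(\GL_n(F))$ is independent of $n$ for $n>2q$, but does not identify this space. The union $\GL_\infty(R)$ is boundedly acyclic for every ring $R$ by~\cite{CFLM}; as the example of $\CC$ shows, this does not descend to finite $n$. We know of no earlier vanishing theorem for $\GL_n(F)$, with $2\leq n<\infty$, in any degree $q\geq4$ and for any field of transcendence degree at least two.

\medskip
A second motivation is that, beyond global fields, the \emph{ordinary} cohomology no longer vanishes. Already $\hh^2(\SL_3(F),\RR)=\mathrm{Hom}(K_2(F),\RR)$ is infinite-dimensional for $F=\FF_p(x,y)$, and the higher groups are unknown. The Beilinson--Parshin conjecture predicts that the stable rational homology comes from diagonal matrices, which would force its Gromov norm to vanish. Theorem~\ref{ithm:GL} gives this consequence unconditionally, and also outside the stable range $q\leq n$ of ordinary homology. Thus no non-zero real characteristic class of degree $0<q\leq 5n/3$ for flat $F^n$-bundles is bounded.

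\subsection*{Arithmetic groups of higher dimension}
Our method applies to rings as well, with no regularity or finite generation assumption.

\begin{ithm}[Rings]\label{ithm:rings}~\\
Let $R$ be a commutative $\FF_p$-algebra of finite Bass stable rank $s$.

Then $\hb^q(\SL_n(R))=0$ and $\hb^q(\GL_n(R))=0$ whenever $q>0$ and $n>2q+s$.
\end{ithm}

\noindent
A Noetherian ring of Krull dimension $d$ has $s\leq d+1$. For the universal lattices of characteristic $p$, we thus find
\[
\hb^q\big(\SL_n(\FF_p[x_1,\ldots,x_d])\big)=0 \qquad\text{for}\quad 0<q\leq (n-d-2)/2 .
\]
When $d=1$, the theorem of~\cite{Flatmates} gives a better range; the point here is that $d$ is arbitrary.

\subsection*{Polylogarithms and our approach}
The space $\hb^3(\GL_2(F))$ consists of the bounded solutions of the five-term equation of the dilogarithm. In characteristic $p$, every solution satisfies $f(x^p)=p^2f(x)$ by the distribution relation~\cite{DS}, and so a bounded one must vanish. We extend this observation in two directions.

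The first concerns the stable range. The Frobenius endomorphism has norm one on chains, whereas its eigenvalues on stable homology are $p,p^2,\ldots$ by the work of Quillen, Hiller and Kratzer. This does not by itself say anything about bounded cocycles that are trivial in ordinary cohomology. To reach these, we adapt the \emph{support control} principle of~\cite[\S2.2]{Flatmates}. Since our complexes are far from acyclic, we do not fill cycles, but only their images under a polynomial in Frobenius. The required control comes for free from the fact that an ultrapower of a field is a field. This proves Theorems~\ref{ithm:classical} and~\ref{ithm:rings}.

The second direction leads beyond the stable range. Galatius--Kupers--Randal-Williams~\cite{GKRW} showed that the unstable homology of $\GL_n(F)$ is governed by its homology with coefficients in the tensor square of the Steinberg module. In degree one, the indecomposable part of the latter is the Goncharov Lie coalgebra of Kupers--Rudenko--Sierra~\cite{KRS}, which is generated by formal multiple polylogarithms. The following statement says in essence that there is no bounded multiple polylogarithm of any weight. We write $\hl$ for $\ell^1$-homology and $\St$ for the $\ell^1$-completed Steinberg module.

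\begin{ithm}[Polylogarithms]\label{ithm:polylog}~\\
Let $F$ be an infinite field of positive characteristic which contains the dyadic roots of unity.

Then $\hl_1(\GL_n(F),\St\otimes\St)=0$ for all $n$.
\end{ithm}

The proof plays a duplication formula against an average over a large finite subfield. Its setting is borrowed: the passage to $\St\otimes\St$ is from~\cite{GKRW}, and the description of this module by symbols, with one basis for each hyperplane, is that of Charlton--Radchenko--Rudenko~\cite{CRR} and of~\cite{KRS}. Since we need these facts with norms, we prove them in the required form. For actual polylogarithms the duplication formula is classical; the issue is to derive it from homological relations alone.

\smallskip
We expect that $\GL_n(F)$ has no bounded cohomology in \emph{any} positive degree when $F$ has positive characteristic, but we have not proved this. For algebraically closed fields, the first space left undecided is $\hb^5(\GL_2(F))$.

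\section{Homological methods}

\subsection{Notation}
A \textbf{module} over a group $G$ is a real Banach space with a linear isometric $G$-action. Complexes are non-negatively graded and have bounded differentials. Direct sums of Banach spaces are $\ell^1$-sums and $\otimes$ is the completed projective tensor product, so that $\ell^1(X)\otimes M=\ell^1(X,M)$. A Banach space is \textbf{projective} if it is isomorphic to a complemented subspace of some $\ell^1(X)$. We write $M[d]$ for $M$ shifted up by $d$ degrees.

The \textbf{$\ell^1$-homology} $\hl_*(G,M)$ is the homology of the bar complex $\ell^1(G^\bullet,M)$; we do not take closures of images. If $M$ is a complex of modules, we use the total complex. If $M=\RR$, we omit it. The following facts are standard, see~\cite{MM,Loeh}.

\begin{enumerate}[(H1)]
\item The functor $\ell^1(X,-)$ is exact, by the open mapping theorem. Hence short exact sequences of complexes give long exact sequences, and equivariant quasi-isomorphisms induce isomorphisms on $\hl_*$.
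\item Shapiro's lemma holds for $\ell^1$-induced modules. In particular, if $M$ is a direct summand of $\ell^1(Z)$ for a free $G$-set $Z$, then $\hl_j(G,M)=0$ for $j>0$ and $\hl_0(G,M)$ is the corresponding summand of $\ell^1(G\backslash Z)$. If $G_0<G$ has finite index, then $\hl_*(G_0,M)$ maps onto $\hl_*(G,M)$.
\item If $U\lhd G$ is amenable, then $\hl_*(G)\cong\hl_*(G/U)$. This is dual to Gromov's mapping theorem~\cite{Gromov}.
\item If $\hl_j(G)=0$ for $0<j\leq q$, then $\hb^j(G)=0$ for $0<j\leq q$.
\end{enumerate}

\begin{lem}\label{lem:Kunneth}
Let $M,M'$ be complexes of modules over $G,G'$ whose terms are projective Banach spaces. If $\hl_j(G,M)=0$ for $j<d$ and $\hl_j(G',M')=0$ for $j<d'$, then $\hl_j(G\times G',M\otimes M')=0$ for $j<d+d'$.

Moreover, $\hl_*(G\times G',M)\cong\hl_*(G,M)$ if $G'$ is amenable and acts trivially on $M$.
\end{lem}

\begin{proof}
The complex computing $\hl_*(G,M)$ has projective terms and is exact below degree $d$. Lifting inductively, we obtain a bounded homotopy from its identity to a chain map $f$ that vanishes below degree $d$. Choose $f'$ likewise. Then $f\otimes f'$ is homotopic to the identity and vanishes below degree $d+d'$. We conclude with the Eilenberg--Zilber equivalence, whose maps and homotopies are bounded in each degree.

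If $G'$ is amenable, then (H3) and the same lifting argument show that its bar complex is boundedly homotopy equivalent to $\RR$. This gives the last statement.
\end{proof}

\subsection{Support control from ultrapowers}
Fix a non-principal ultrafilter $\omega$ on $\NN$. We write $G_\omega$ for the ultrapower of a group $G$, and likewise for rings. An endomorphism of $G$ acts on $G_\omega$, on chains and on homology; we denote all these maps by the same letter.

\begin{prop}\label{prop:control}
Let $\fhi$ be an endomorphism of a group $G$ and let $p\geq2$ and $q\geq1$ be integers. Suppose that for $0<j\leq q$, every element of $\hh_j(G_\omega,\QQ)$ is annihilated by $\prod_{i=1}^k(\fhi-p^i)$ for some $k$.

Then $\hl_j(G)=0$ for all $0<j\leq q$.
\end{prop}

\begin{proof}
Let $P_k=k!\prod_{i=1}^k(X-p^i)$. Then $P_l$ divides $P_k$ in $\ZZ[X]$ for $l\leq k$, and every element of $\hh_j(G_\omega,\ZZ)$ is annihilated by some $P_l(\fhi)$. We work with integral chains in the bar complex and their $\ell^1$-norms.

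\smallskip
We claim that for $0<j\leq q$ and $m\in\NN$ there are $k$ and $C$ with the following property: for every integral $j$-cycle $z$ of $G$ with $\|z\|\leq m$, the cycle $P_k(\fhi)z$ bounds an integral chain of norm at most $C$.

Suppose not. Let $C_k=k\max_{l\leq k}\|P_k/P_l\|$, where the norm of a polynomial is the sum of the absolute values of its coefficients. For each $k$ there is a cycle $z_k$ with $\|z_k\|\leq m$ such that $P_k(\fhi)z_k$ bounds no integral chain of norm at most $C_k$. Each $z_k$ is a sum of at most $m$ signed simplices, and the number of terms and their signs are constant for $\omega$-almost all $k$. Thus $(z_k)$ defines a chain $z$ of $G_\omega$.

A linear identity between finitely many simplices depends only on which of them coincide. Hence it holds in $G_\omega$ if and only if it holds for $\omega$-almost all $k$. In particular $z$ is a cycle, so that $P_l(\fhi)z=\partial y$ for some $l$ and some integral chain $y$. It follows in turn that $P_l(\fhi)z_k=\partial y_k$ with $\|y_k\|\leq\|y\|$ for almost all $k$. Take such a $k\geq\max(l,\|y\|)$ and apply $(P_k/P_l)(\fhi)$. This contradicts the choice of $z_k$ and proves the claim.

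\smallskip
Next we construct, by induction on $j\leq q$, a product $P$ of polynomials $P_k$ and bounded maps $s_1,\ldots,s_j$ on integral chains, such that
\begin{equation}\label{eq:homotopy}
P(\fhi)=\partial s_i+s_{i-1}\partial \qquad\text{on $i$-chains, for } 1\leq i\leq j.
\end{equation}
Here $s_0=0$, and we recall that $\partial$ vanishes on $1$-chains. We start from $P=1$. Suppose that~\eqref{eq:homotopy} holds below $j$. For every $j$-simplex $\sigma$, the chain $z_\sigma=P(\fhi)\sigma-s_{j-1}\partial\sigma$ is a cycle whose norm is bounded independently of $\sigma$. The claim provides $k$ and chains $y_\sigma$ of bounded norm with $P_k(\fhi)z_\sigma=\partial y_\sigma$. Replace $P$ by $P_kP$, replace $s_i$ by $P_k(\fhi)s_i$ for $i<j$, and set $s_j\sigma=y_\sigma$. Then~\eqref{eq:homotopy} holds up to $j$.

\smallskip
The maps $s_i$ extend to real $\ell^1$-chains. On these, $\fhi$ has norm at most one, so that $P(\fhi)$ is an invertible chain map. Every $\ell^1$-cycle $z$ of degree $0<j\leq q$ is therefore the boundary of $P(\fhi)^{-1}s_jz$.
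\end{proof}

\section{The double Steinberg module}\label{sec:Steinberg}

In this section and the next, $F$ is an infinite field, $V$ is an $F$-vector space of dimension $n\geq1$ and $G=\GL(V)$.

\subsection{Integrable words}
Let $T_j(V)$ be the $\ell^1$-space on the flags $0\subsetneq U_1\subsetneq\cdots\subsetneq U_j=V$, with the differential that omits the proper subspaces with alternating signs. Up to a shift, $T(V)$ is the completed augmented chain complex of the Tits building. The completed \textbf{Steinberg module} $\St$ is the kernel of $\partial$ on $T_n(V)$.

A \textbf{word} is a sequence $(\ell_1,\ldots,\ell_n)$ of lines, its \textbf{letters}, whose direct sum is $V$. It determines the complete flag $\ell_1\subset\ell_1+\ell_2\subset\cdots$, to which it is said to be \textbf{adapted}. It also determines the \textbf{apartment class} $[\ell_1,\ldots,\ell_n]\in\St$, which is the alternating sum of the flags of all its permutations.

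The Solomon--Tits theorem holds with norms (compare~\cite{KS}).

\begin{lem}\label{lem:ST}
The subspace $\St$ is complemented in $T_n(V)$ and the inclusion $\St[n]\to T(V)$ is a bounded homotopy equivalence. The apartment classes of the words adapted to any given complete flag form an $\ell^1$-basis of $\St$, up to equivalence of norms.
\end{lem}

\begin{proof}
Fix a chamber. Any $m$ simplices of the building lie in a union of $m$ apartments containing this chamber. This union has a bounded number of simplices. It has no reduced homology below the top dimension, by the usual shelling according to the distance from the chamber~\cite[\S4.12]{AB}. By support control~\cite[\S2.2]{Flatmates}, there is a bounded map $s$, preserving finite supports, with $1=\partial s+s\partial$ below degree $n$. Then $1-s\partial$ projects $T_n(V)$ onto $\St$, which gives the first sentence. It also shows that finitely supported cycles are dense in $\St$.

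The given apartment classes are a basis of the finitely supported cycles. The coefficient of such a class in a cycle is, up to sign, the coefficient of its unique chamber opposite the fixed one. This gives the second sentence.
\end{proof}

Let $\sW(V)$ be the $\ell^1$-space on the words. We view $c\in\sW(V)$ as a linear form on non-commutative polynomials in symbols $t_\ell$ indexed by lines. Its value on $t_{\ell_1}\cdots t_{\ell_n}$ is $c(\ell_1,\ldots,\ell_n)$, and it vanishes on the monomials that are not words. We call $c$ \textbf{integrable} if
\begin{equation}\label{eq:integrable}
\sum_{\ell'\subset\Pi}c\big(u\,[t_\ell,t_{\ell'}]\,v\big)=0
\end{equation}
for all planes $\Pi\se V$, all lines $\ell\subset\Pi$ and all monomials $u,v$. The sum converges absolutely. Let $M(V)$ be the module of integrable elements.

\begin{lem}\label{lem:words}
The module $M(V)$ is isomorphic to $\St\otimes\St$ and is complemented in $\sW(V)$ as a Banach space.
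\end{lem}

\begin{proof}
Send each word to the tensor product of its apartment class with its flag. By Lemma~\ref{lem:ST}, this is an isomorphism $\sW(V)\cong\St\otimes T_n(V)$, and $\St\otimes\St$ is the complemented subspace $\ker(1\otimes\partial)$. Thus $c$ lies in $\St\otimes\St$ if and only if the following holds for every flag that lacks only its $i$th term: the sum of $c(w)[w]$ over the words $w$ adapted to one of its completions is zero.

Fix one completion. For such a word $w=(\ldots,\ell,\ell',\ldots)$, with $\ell,\ell'$ in positions $i,i+1$, let $\ell_0$ be the line of $\Pi=\ell+\ell'$ that lies in the $i$th term of the fixed completion. We have the usual relation
\[
[\ldots,\ell,\ell',\ldots]=[\ldots,\ell_0,\ell',\ldots]-[\ldots,\ell_0,\ell,\ldots],
\]
where a class with a repeated letter is zero. The non-zero terms on the right belong to the basis given by the completion. Collecting the coefficient of $[\ldots,\ell_0,\ell,\ldots]$ yields~\eqref{eq:integrable} for $\ell\neq\ell_0$. Since the completion was arbitrary, we obtain exactly the conditions~\eqref{eq:integrable}.
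\end{proof}

For $V=U\oplus U'$, there is a shuffle product $\sW(U)\otimes\sW(U')\to\sW(V)$. In the other direction, deconcatenation maps $\sW(V)$ to the sum of these tensor products over all such decompositions. Both operations are bounded, and we check that both preserve $M$.

For a shuffle product, a non-zero term in~\eqref{eq:integrable} requires that $\Pi$ lie in $U$, lie in $U'$, or be the sum of a line of $U$ and a line of $U'$. In the first two cases we use the integrability of one factor. In the third, the two orders of these two lines have the same coefficient. For deconcatenation, each component is integrable in each variable separately. It therefore lies in $M(U)\otimes M(U')$, since $M(U)$ and $M(U')$ are complemented.

Let $\mu_k$ be the $k$-fold shuffle product and $\Delta_k$ the deconcatenation into $k$ non-empty words. The first \textbf{Eulerian idempotent} $\eul$ is the convolution logarithm of the identity, so that
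\begin{equation}\label{eq:Euler}
\eul=\sum_{k\geq1}\frac{(-1)^{k-1}}{k}\,\mu_k\Delta_k
\qquad\text{and}\qquad
1=\sum_{k\geq1}\frac1{k!}\,\mu_k\,\eul^{\otimes k}\Delta_k .
\end{equation}
On words of length $n$, it acts as an idempotent of $\QQ[S_n]$ permuting the letters. Its kernel is spanned by the shuffle products of non-empty words, and this span is the annihilator of the Lie monomials~\cite[Ch.~3]{Reutenauer}. In particular, $\eul$ kills all $S_n$-invariant vectors when $n\geq2$.

By~\eqref{eq:Euler}, $\eul$ preserves $M(V)$. We set $N(V)=\eul M(V)$. This is a projective Banach space, and $N(V)=\RR$ if $n=1$. The second identity in~\eqref{eq:Euler} shows:

\begin{lem}\label{lem:retract}
The $G$-module $M(V)$ is a direct summand of
\[
\bigoplus_{V=V_1\oplus\cdots\oplus V_k}N(V_1)\otimes\cdots\otimes N(V_k),
\]
where the sum runs over all ordered decompositions into non-zero subspaces.\qed
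\end{lem}

\subsection{Freeness}
We identify $V$ with the space of vectors in $F^{n+1}$ whose coordinates sum to zero, and write $v_0,\ldots,v_n$ for the standard basis of $F^{n+1}$. A linear form on $V$ is then a tuple $x=(x_0,\ldots,x_n)$ modulo constants. We single out the form $o=(0,1,\ldots,1)$.

The \textbf{root} $ij$ is the line spanned by $v_i-v_j$. A word of roots is a spanning tree on $\{0,\ldots,n\}$ with ordered edges; we call it a \textbf{tree}. The roots outside $\ker o$ are $01,\ldots,0n$.

\begin{lem}\label{lem:eta}
There is $\eta\in M(V)$, supported on trees, whose restriction to the words with no letter in $\ker o$ is the single word $(01,\ldots,0n)$.
\end{lem}

\begin{proof}
We use the infinitesimal Artin representation on the free associative algebra $\RR\langle y_1,\ldots,y_n\rangle$, compare~\cite{Kohno}. Let $t_{0i}$ act as left multiplication by $y_i$. For $i,j>0$, let $t_{ij}$ act as the derivation with $y_i\mapsto[y_i,y_j]$ and $y_j\mapsto[y_j,y_i]$ which kills the other generators. A direct check gives
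\[
[t_{ij},t_{kl}]=0\qquad\text{and}\qquad[t_{ij},t_{ik}+t_{jk}]=0
\]
for distinct indices in $\{0,\ldots,n\}$. For a tree $(\ell_1,\ldots,\ell_n)$, let $\eta(\ell_1,\ldots,\ell_n)$ be the coefficient of $y_1\cdots y_n$ in $t_{\ell_1}\cdots t_{\ell_n}(1)$. Set $\eta=0$ on all other words. In any characteristic, a plane with more than one root contains either exactly two roots $ij,kl$ or exactly three roots $ij,ik,jk$. Hence the two relations above give~\eqref{eq:integrable}. The statement on the restriction is clear.
\end{proof}

Let $X$ be the set of non-zero linear forms on $V$. For $h\in X$, let $\sW_h$ be the $\ell^1$-space on the words with no letter in $\ker h$. The restriction $\sW(V)\to\sW_h$ commutes with $\eul$.

\begin{lem}\label{lem:free}
For every $h\in X$, the restriction $N(V)\to\eul\sW_h$ is an isomorphism.
\end{lem}

\begin{proof}
The group $G$ is transitive on the pairs consisting of $h$ and a word with no letter in $\ker h$. Therefore, the translates of $\eta$ lift all these words to $M(V)$ with the same norm. Applying $\eul$, we obtain surjectivity.

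Suppose that $c\in N(V)$ restricts to zero. Since $c=\eul c$, it suffices to show that $c$ vanishes on every Lie monomial whose letters form a word. We argue by induction on the number of letters in $\ker h$; if there is none, this is the assumption.

At least one letter lies outside $\ker h$, and the monomial is a linear combination of left-normed brackets starting with that letter. In such a bracket, let $\ell_0$ be the first letter in $\ker h$. It occurs as $[u,t_{\ell_0}]$, where $u$ is a Lie monomial with no letter in $\ker h$. By the Leibniz rule, $[u,t_{\ell_0}]$ is a sum of terms obtained from $u$ by replacing one symbol $t_\ell$ with $[t_\ell,t_{\ell_0}]$. By~\eqref{eq:integrable}, the value of $c$ does not change if we further replace $[t_\ell,t_{\ell_0}]$ with
\[
-\sum_{\ell'\subset\ell+\ell_0,\ \ell'\neq\ell_0}[t_\ell,t_{\ell'}].
\]
None of these $\ell'$ lies in $\ker h$, so each term vanishes by induction.
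\end{proof}

Assume now $n\geq2$. The modules $\ell^1(X^{j+1})\otimes N(V)$, with the simplicial differential, form a resolution of $N(V)$. By Lemma~\ref{lem:free}, the $j$th one is isomorphic to $\eul\,\ell^1(Z_j)$, where $Z_j$ consists of the tuples $(h_0,\ldots,h_j,w)$ such that the word $w$ has no letter in $\ker h_0$. The $G$-action on $Z_j$ is free, and its orbits are classified by the values of the ratios $h_i/h_0$ on the letters of $w$. Thus (H1) and (H2) show that $\hl_*(G,N(V))$ is the homology of a complex $E_\bullet$ with
\begin{equation}\label{eq:E}
E_j=\eul\,\ell^1\big((F^n\setminus\{0\})^j\big),
\end{equation}
where $S_n$ permutes the coordinates of $F^n$. Since $E_0=\eul\RR=0$, we conclude
\begin{equation}\label{eq:H0}
\hl_0(G,N(V))=0\qquad(n\geq2).
\end{equation}

\subsection{Duplication}
The next proposition is the heart of the unstable argument.

\begin{prop}\label{prop:H1}
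Suppose that $F$ has positive characteristic and contains the dyadic roots of unity. Then $\hl_1(G,N(V))=0$ for $n\geq2$.
\end{prop}

\begin{proof}
We must show that $\partial\colon E_2\to E_1$ is onto. For $a\in F^n\setminus\{0\}$, let $I(a)=\eul\delta_a\in E_1$. The \textbf{weight} of a formal linear combination of the $I(a)$ is the sum of the absolute values of its coefficients. All arithmetic operations on vectors will be taken coordinatewise. We call $a$ \textbf{regular} if its coordinates are non-zero and distinct.

For a form $x$ and a tree $\tau$, let $x(\tau)\in F^n$ list the differences $x_i-x_j$, $i>j$, along the edges of $\tau$. The map $x\mapsto x(\tau)$ is a linear bijection. For $h,x\in X$, the image of $(h,x)\otimes\eul\eta$ in $E_1$ is
\begin{equation}\label{eq:bracket}
\langle h,x\rangle=\sum_{\tau\,:\ h(\tau)\in(F^\times)^n}\eta(\tau)\,I\big(x(\tau)/h(\tau)\big).
\end{equation}
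Its weight is at most $\kappa=\sum_\tau|\eta(\tau)|$, and $\langle o,(0,a)\rangle=I(a)$ by Lemma~\ref{lem:eta}.

We write $u\sim u'$ if $u-u'=\partial y$ with $\|y\|$ bounded independently of the vectors and forms involved. The bound may depend on $n$ and on the integer $m$ and the finite subfield $\kk\se F$ that appear below. The only boundaries that we use are those of the elements $(h,h',x)\otimes\eul\eta$, which give
\begin{equation}\label{eq:cocycle}
\langle h,x\rangle\sim\langle h,h'\rangle+\langle h',x\rangle .
\end{equation}

\smallskip\noindent\emph{Step 1: constants.}
Since $\eul$ kills symmetric vectors, $I(\lambda,\ldots,\lambda)=0$ for $\lambda\in F^\times$. Thus $\langle x,\lambda x\rangle=0$, and~\eqref{eq:cocycle} implies
\begin{equation}\label{eq:homog}
I(\lambda a)\sim I(a).
\end{equation}
Let $\kk\se F$ be a subfield with $r<\infty$ elements and let $X(\kk)$ be the set of non-zero forms defined over $\kk$. For $h\in X(\kk)$, the sum of $\langle h,x\rangle$ over $x\in X(\kk)$ is a multiple of $\sum_{a\in\kk^n\setminus\{0\}}I(a)$, which vanishes by symmetry. Averaging~\eqref{eq:cocycle} over $x\in X(\kk)$, we obtain $\langle h,h'\rangle\sim0$ for all $h,h'\in X(\kk)$. Consequently,
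\begin{equation}\label{eq:const}
\langle h,(0,a)\rangle\sim I(a)\qquad\text{for all }h\in X(\kk).
\end{equation}

\smallskip\noindent\emph{Step 2: averaging.}
Let $a$ be regular and $x=(0,a)$. We sum~\eqref{eq:const} over $h\in X(\kk)$. For each tree, $h\mapsto h(\tau)$ is a bijection from $X(\kk)$ to $\kk^n\setminus\{0\}$. Hence~\eqref{eq:bracket} yields
\begin{equation}\label{eq:average}
(r^n-1)\,I(a)\sim\sum_\tau\eta(\tau)\sum_{\zeta\in(\kk^\times)^n}I\big(\zeta\,x(\tau)\big).
\end{equation}

\smallskip\noindent\emph{Step 3: duplication.}
Keep $a$ regular and $x=(0,a)$. Let $x^+(\tau)$ list the sums $x_i+x_j$ along the edges of $\tau$. Since $x^2(\tau)=x(\tau)\,x^+(\tau)$, the relations~\eqref{eq:cocycle} and~\eqref{eq:bracket} give
\begin{equation}\label{eq:square}
I(a^2)-I(a)\sim\langle x,x^2\rangle=\sum_\tau\eta(\tau)\,I\big(x^+(\tau)\big).
\end{equation}
In characteristic two we have $x^+(\tau)=x(\tau)$. The right hand side of~\eqref{eq:square} is then that of~\eqref{eq:average} for $\kk=\FF_2$, and so
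\begin{equation}\label{eq:dup2}
I(a^2)\sim2^n\,I(a).
\end{equation}
In odd characteristic, consider the non-constant tuples $\epsilon\in\{\pm1\}^{n+1}$ with $\epsilon_0=1$. They are forms defined over the prime field. We have $\epsilon(\tau)\in(F^\times)^n$ if and only if $\epsilon$ is a proper two-colouring of $\tau$, and in that case $(\epsilon x)(\tau)/\epsilon(\tau)=x^+(\tau)/2$. Every tree has exactly one such colouring. Therefore
\[
\sum_\epsilon\langle\epsilon,\epsilon x\rangle=\sum_\tau\eta(\tau)\,I\big(x^+(\tau)/2\big).
\]
We apply~\eqref{eq:const} on the left, and~\eqref{eq:homog} and~\eqref{eq:square} on the right. The result is
\begin{equation}\label{eq:dup}
I(a^2)\sim\sum_{\epsilon\in\{\pm1\}^n}I(\epsilon a).
\end{equation}

\smallskip\noindent\emph{Step 4: contraction.}
Fix $m\geq1$. We claim that for regular $a$, the element $I(a)$ is equivalent to a combination of weight at most $\kappa(1+2n^2)2^{-m}$.

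In characteristic two, squaring preserves regularity and~\eqref{eq:dup2} gives $I(a)\sim2^{-nm}I(a^{2^m})$, which suffices.

In odd characteristic, choose $\kk$ such that $2^m$ divides $r-1$. For $b\in(F^\times)^n$ and $0\leq j\leq m$, let $A_j(b)$ be the average of $I\big((\zeta b)^{2^j}\big)$ over $\zeta\in(\kk^\times)^n$. Let $j<m$. Since $-1$ is a $2^j$th power in $\kk$, the distribution of $(\zeta b)^{2^j}$ is invariant under all sign changes. Moreover, this vector is regular except with probability at most $\binom n2\,2^{j-m}$. Applying~\eqref{eq:dup} to its regular values, we find
\[
A_j(b)\sim2^{-n}A_{j+1}(b)+R_j,\qquad\text{with $R_j$ of weight at most }n^2\,2^{j-m}.
\]
Thus $A_0(b)$ is equivalent to a combination of weight at most
\[
2^{-nm}+\sum_{j<m}2^{-nj}\,n^2\,2^{j-m}\ \leq\ (1+2n^2)\,2^{-m}.
\]
By~\eqref{eq:average}, $I(a)$ is equivalent to $\frac{(r-1)^n}{r^n-1}\sum_\tau\eta(\tau)A_0(x(\tau))$. The claim follows.

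\smallskip\noindent\emph{Step 5: conclusion.}
Let now $a\neq0$ be arbitrary and $x=(0,a)$. For any $h\in X$ we have $I(a)\sim\langle o,h\rangle-\langle x,h\rangle$. If $h$ avoids finitely many hyperplanes, then only regular vectors occur in the expansion~\eqref{eq:bracket} of the right hand side. Such an $h$ exists because $F$ is infinite.

Choose $m$ with $2\kappa^2(1+2n^2)2^{-m}\leq1/2$. By Step~4, every $I(a)$ is equivalent to a combination of weight at most $1/2$. In other words, the surjection $I\colon\ell^1(F^n\setminus\{0\})\to E_1$ satisfies $I=\partial J+IL$ for bounded operators $J$ and $L$ with $\|L\|\leq1/2$. Therefore $I=\partial J(1-L)^{-1}$, and $\partial$ is onto.
\end{proof}

We can now prove Theorem~\ref{ithm:polylog} together with its counterpart in degree zero.

\begin{thm}\label{thm:Steinberg}
Let $A\in\St$ be an apartment class. The space $\hl_0(G,\St\otimes\St)$ is one-dimensional and spanned by the class of $A\otimes A$.

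If $F$ has positive characteristic and contains the dyadic roots of unity, then $\hl_1(G,\St\otimes\St)=0$.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:words} and~\ref{lem:retract} and by (H2), $\hl_j(G,\St\otimes\St)$ is a summand of
\[
\bigoplus_{n_1+\cdots+n_k=n}\hl_j\Big(\prod_i\GL_{n_i}(F),\ \bigotimes_iN(F^{n_i})\Big).
\]
If some $n_i\geq2$, then the corresponding term vanishes for $j=0$ by~\eqref{eq:H0} and Lemma~\ref{lem:Kunneth}. Under the additional hypothesis, it also vanishes for $j=1$ by Proposition~\ref{prop:H1}. The remaining term is $\hl_j$ of an abelian group, which is $\RR$ for $j=0$ and zero otherwise.

Finally, summation along the diagonal is a bounded invariant linear form on $T_n(V)\otimes T_n(V)$. It takes the value $n!$ on $A\otimes A$, so that this class is non-zero.
\end{proof}

\section{The decomposition complex}

We now turn Theorem~\ref{thm:Steinberg} into a stability theorem. The argument is an $\ell^1$-version of the cellular method of~\cite{GKRW}, written out on chains. The gain over ordinary homology is that tori become invisible.

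\subsection{Decompositions and stability}
Let $\sD(V)$ be the set of unordered decompositions of $V$ as a direct sum of non-zero subspaces, called \textbf{blocks}. We write $\pi'\leq\pi$ if $\pi'$ refines $\pi$, so that $\{V\}$ is the greatest element. Let $|\pi|$ be the number of blocks of $\pi$ and $G_\pi$ its stabiliser.

Let $Q(\pi)$ be the complex which in degree $j$ is the $\ell^1$-space on the chains $\pi_0<\cdots<\pi_j=\pi$. Its differential is the simplicial one, except that the face omitting $\pi_j$ is set to zero. Write $Q(V)=Q(\{V\})$. If $V$ is a line, then $Q(V)=\RR$.

The poset below $\pi$ is the product of the posets $\sD(U)$ for $U\in\pi$. Hence the Eilenberg--Zilber map is a bounded homotopy equivalence between $\bigotimes_{U\in\pi}Q(U)$ and $Q(\pi)$. It is equivariant for the finite index subgroup $\prod_U\GL(U)$ of $G_\pi$. By Lemma~\ref{lem:Kunneth} and (H2), we deduce:
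\begin{equation}\label{eq:additive}
\begin{gathered}
\text{if }\hl_j(\GL(U),Q(U))=0\text{ for all $U\in\pi$ and $j<d_U$,}\\
\text{then }\hl_j(G_\pi,Q(\pi))=0\text{ for all }j<\textstyle\sum_Ud_U.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:stability}
Let $\lambda>1$. Suppose that $\hl_j(\GL_a(F),Q(F^a))=0$ for all $a\geq2$ and $j<\lambda a$.

Then $\hl_q(\GL_n(F))\to\hl_q(\GL_{n+1}(F))$ is injective for all $q\leq\lambda n$.
\end{prop}

\begin{proof}
Let $V'=V\oplus\ell$ for a line $\ell$. The $\ell^1$-chain complexes of the posets $\sD(V)$ and $\sD(V')$ are resolutions of $\RR$, since both posets have a greatest element. The map $\pi\mapsto\pi\cup\{\ell\}$ therefore induces the stabilisation map on $\hl_*$.

Filter both complexes by the number of blocks of the top element of a chain. By (H2), the graded pieces contribute one term $\hl_*(G_\pi,Q(\pi))$ for each partition of $n$, respectively of $n+1$. The map adds a part of size one to the partition.

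Suppose that $\pi$ consists of $m$ lines and of a family $\pi'$ of larger blocks. Then $G_\pi$ is the product of the stabiliser of $\pi'$, within the sum of its blocks, and of the amenable group $F^\times\wr S_m$. The latter acts trivially on $Q(\pi)=Q(\pi')$. By Lemma~\ref{lem:Kunneth}, adding a line therefore induces an isomorphism on the corresponding term.

The terms that are missed belong to the partitions of $n+1$ with no part of size one. By~\eqref{eq:additive}, they vanish in degrees less than $\lambda(n+1)$. Hence so does the homology of the mapping cone. It remains to note that $q+1<\lambda(n+1)$ when $q\leq\lambda n$.
\end{proof}

\subsection{The vanishing line}

\begin{thm}\label{thm:line}
Let $n\geq2$. Then $\hl_j(G,Q(V))=0$ for $j<2n-1$.

If $F$ has positive characteristic and contains the dyadic roots of unity, then this holds for $j<2n$.
\end{thm}

\begin{proof}
Set $\theta=1$ under the additional hypothesis and $\theta=0$ otherwise. We prove the vanishing for $j<2n-1+\theta$ by induction on $n$. To this end, we construct a complex $K$ and compute its homology in two ways. We omit the group $G$ from the notation $\hl_j(G,-)$.

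\smallskip
Let $S^1=\Delta^1/\partial\Delta^1$ and $Y=S^1\wedge S^1$. The set $Y_m^\circ$ of $m$-simplices of $Y$ other than the base point is $\{1,\ldots,m\}^2$. Define $K_{j,m}$ to be the $\ell^1$-space on the pairs
\[
(\pi_0<\cdots<\pi_j,\ f),\qquad \pi_i\in\sD(V),\quad f\colon\pi_j\to Y_m^\circ .
\]
The faces in the direction $j$ omit one $\pi_i$; when $\pi_j$ is omitted, $f$ is pulled back to $\pi_{j-1}$. The faces in the direction $m$ are those of $Y$, with value zero as soon as a block is sent to the base point. Let $K$ be the total complex.

\smallskip\noindent\emph{First computation.}
Let $B_m$ be the $\ell^1$-space on the decompositions $V=\bigoplus_{y\in Y_m^\circ}V_y$, where zero summands are allowed. The faces of $Y$ turn $B$ into a complex. Summing the blocks with the same label defines an augmentation $K_{0,m}\to B_m$. The part of $K_{\bullet,m}$ above a given decomposition is the chain complex of the poset of its refinements. This poset has a greatest element, so that the augmentation $K\to B$ is a quasi-isomorphism.

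Let $D$ be the pointed simplicial set whose $m$-simplices are the weak flags $0=U_0\se\cdots\se U_m=V$ and a base point. Its normalised reduced $\ell^1$-chain complex is $T(V)$, up to signs. A decomposition indexed by $\{1,\ldots,m\}^2$ determines two weak flags, by partial sums of rows and of columns. This defines a chain map from $B$ to the reduced $\ell^1$-chains of $D\wedge D$.

Any two flags have a common splitting, and they determine the dimensions of its summands. Hence this map is bijective on $G$-orbits of $m$-simplices. The stabiliser of the two flags is the semi-direct product of the stabiliser of the splitting with a unipotent normal subgroup. By (H2) and (H3), the map induces an isomorphism on $\hl_*$ for each $m$, and hence for the total complexes. Using Eilenberg--Zilber and Lemma~\ref{lem:ST}, we conclude
\begin{equation}\label{eq:K}
\hl_j(K)\ \cong\ \hl_j\big(T(V)\otimes T(V)\big)\ \cong\ \hl_{j-2n}(\St\otimes\St).
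\end{equation}

\smallskip\noindent\emph{Second computation.}
Let $K^k\se K$ be the subcomplex defined by $|\pi_j|\geq k$, so that $K=K^1$. The quotient $K^k/K^{k+1}$ is the sum, over all $\pi$ with $|\pi|=k$, of the tensor product of $Q(\pi)$ with the reduced chain complex of $Y^{\wedge\pi}$. The latter complex is finite-dimensional in each degree. It is equivalent to $\RR[2k]$ as a complex of representations of the symmetric group, the action on $\RR$ being trivial because $Y$ is an even sphere. Each orbit of decompositions thus contributes
\begin{equation}\label{eq:graded}
\hl_{j-2|\pi|}\big(G_\pi,Q(\pi)\big)\qquad\text{in degree }j.
\end{equation}

For the decompositions into lines, $G_\pi$ is amenable and $Q(\pi)=\RR$. Hence $\hl_*(K^n)$ is $\RR$, concentrated in degree $2n$. Its generator is the fundamental class of $Y^{\wedge\pi}=(S^1)^{\wedge\pi}\wedge(S^1)^{\wedge\pi}$. Under~\eqref{eq:K}, it is sent to $\pm A\otimes A$, where $A$ is an apartment class of $\pi$. Theorem~\ref{thm:Steinberg} now shows that $\hl_j(K^n)\to\hl_j(K)$ is bijective for $j\leq2n+\theta$. Therefore
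\begin{equation}\label{eq:KKn}
\hl_j(K/K^n)=0\qquad\text{for }j\leq2n+\theta.
\end{equation}

Next, let $1<|\pi|<n$. Then $\pi$ has $k\geq1$ blocks that are not lines, of total dimension $b$ say, and $|\pi|=k+n-b$. All blocks have dimension less than $n$. By induction and~\eqref{eq:additive}, the term~\eqref{eq:graded} vanishes for
\[
j<(2b-k+\theta k)+2(k+n-b)=2n+k+\theta k.
\]
In particular $\hl_j(K^2/K^n)=0$ for $j\leq2n+\theta$. Together with~\eqref{eq:KKn}, this gives $\hl_j(K/K^2)=0$ for $j\leq2n+\theta$. By~\eqref{eq:graded}, this group is $\hl_{j-2}(Q(V))$, and the induction is complete.
\end{proof}

\section{Vanishing theorems}

\subsection{Frobenius}
Let $R$ be a commutative $\FF_p$-algebra. Raising all entries to the $p$th power defines the Frobenius endomorphism $\fhi$ of $\GL_n(R)$ and of the union $\GL_\infty(R)$. We use the following theorem of Quillen, Hiller and Kratzer, see~\cite{Hiller,Kratzer} and~\cite[IV.5]{Weibel}. For every $m\geq1$, Frobenius acts on $K_m(R)$ as the Adams operation $\psi^p$, and $K_m(R)\otimes\QQ$ is the direct sum over $i\geq1$ of subspaces on which $\psi^p$ is multiplication by $p^i$.

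\begin{prop}\label{prop:criterion}
Let $G<\GL_n(R)$ be a subgroup with $\fhi(G)\se G$. Suppose that the inclusion $G_\omega<\GL_\infty(R_\omega)$ is injective on rational homology in degrees at most $q$.

Then $\hl_j(G)=0$, and hence $\hb^j(G)=0$, for all $0<j\leq q$.
\end{prop}

\begin{proof}
The space $B\GL_\infty(R_\omega)^+$ is a connected H-space. By the Milnor--Moore theorem, its rational homology is the free graded-commutative algebra on the groups $K_m(R_\omega)\otimes\QQ$ with $m\geq1$. Frobenius commutes with block sums and thus acts as an algebra endomorphism. In positive degrees, $\hh_*(\GL_\infty(R_\omega),\QQ)$ is therefore a sum of eigenspaces for the eigenvalues $p^i$ with $i\geq1$. By injectivity, the hypothesis of Proposition~\ref{prop:control} is satisfied. The last assertion is (H4).
\end{proof}

\subsection{Classical and arithmetic groups}
We need the following stability theorems in ordinary homology.

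\begin{enumerate}[(S1)]
\item For an infinite field $F$, the map $\hh_j(\GL_n(F),\QQ)\to\hh_j(\GL_{n+1}(F),\QQ)$ is bijective for $j\leq n$ by~\cite{Suslin}, and injective for $j=n+1$ by~\cite{GKRW}.
\item For an infinite field, the stabilisation maps for $\SL_n$, $\Sp_{2n}$, $\OO_{n,n}$ and $\UU_{n,n}$ are bijective on $\hh_j$ for $j<n$. See~\cite{Schlichting} for the first family and~\cite{SW} for the others.
\item For a commutative ring $R$ of stable rank $s$, the map $\hh_j(\SL_n(R))\to\hh_j(\SL_{n+1}(R))$ is bijective for $n>2j+s$ by~\cite[\S4]{vdK}.
\end{enumerate}

\noindent
We also recall that $\SL_\infty(R)\to\GL_\infty(R)$ is injective on homology. Indeed, the homomorphism $g\mapsto(\det g)^{-1}\oplus g$ induces a left inverse.

\begin{proof}[Proof of Theorem~\ref{ithm:rings}]
We have $\SL_n(R)_\omega=\SL_n(R_\omega)$. A bound on the stable rank is a first order property, so that $R_\omega$ has stable rank at most $s$. Thus (S3) and Proposition~\ref{prop:criterion} give the statement for $\SL_n(R)$. This group is normal in $\GL_n(R)$ with abelian quotient. The restriction from $\GL_n(R)$ is therefore injective in bounded cohomology.
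\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:classical}]
We can assume that $F$ is infinite. The group $G$ is preserved by Frobenius, which commutes with any field involution. Its ultrapower is the group of the same type over $F_\omega$. For $\SL_n$, we conclude from (S2) and Proposition~\ref{prop:criterion}.

Let now $G_n$ denote one of the other three families over $F_\omega$, namely the isometry group of a sum of $n$ hyperbolic planes. By (S2) and Proposition~\ref{prop:criterion}, it suffices to show that $G_\infty\to\GL_\infty(F_\omega)$ is injective on rational homology.

Suppose that $x\neq0$ is an element of least degree in the kernel. By minimality, $x$ is primitive for the coproduct. For $n$ large, it therefore comes from a primitive class of $G_n$ that dies in $\GL_{2n}(F_\omega)$. Let $b$ be a non-degenerate symmetric bilinear form over $\FF_p$. Tensoring with $b$ takes hyperbolic spaces to hyperbolic spaces, and thus defines a homomorphism $\rho_b\colon G_n\to G_\infty$ up to conjugation. Since the class is primitive, its image $\rho_b(x)$ is additive under orthogonal sums of $b$.

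We have $\rho_{\langle1\rangle}(x)=x$. If $b$ is the hyperbolic plane, then $\rho_b$ factors through $\GL_{2n}(F_\omega)$, embedded as the stabiliser of a pair of complementary Lagrangians. Hence $\rho_b(x)=0$. But $b\perp b\perp\langle1\rangle$ is isometric to the sum of five copies of $\langle1\rangle$ over $\FF_p$. For odd $p$, the two forms have the same dimension and discriminant; for $p=2$, they have the same dimension and neither is alternating. It follows that $x=5x$, a contradiction.
\end{proof}

\subsection{General linear groups}

\begin{proof}[Proof of Theorem~\ref{ithm:GL}]
We can assume that $F$ is infinite. By (S1) and Proposition~\ref{prop:criterion},
\begin{equation}\label{eq:stable}
\hl_q(\GL_n(F))=0\qquad\text{for }0<q\leq n+1.
\end{equation}

If $F$ contains the dyadic roots of unity, then Theorem~\ref{thm:line} verifies the hypothesis of Proposition~\ref{prop:stability} for $\lambda=2$.

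In general, we verify it for $\lambda=5/3$. For $a\geq3$ it follows from Theorem~\ref{thm:line}, because $5a/3\leq2a-1$. For $a=2$, the complex $Q(F^2)$ is the augmentation $\ell^1(\GL_2(F)/H)\to\RR$, where $H$ is the amenable group of monomial matrices. Its $\ell^1$-homology is thus the reduced $\ell^1$-homology of $\GL_2(F)$. By~\eqref{eq:stable}, this vanishes in degrees at most $3$, as required.

In both cases, let $0<q\leq\lambda n$. Proposition~\ref{prop:stability} shows that $\hl_q(\GL_n(F))$ injects into $\hl_q(\GL_{n'}(F))$ for all $n'\geq n$. The latter space is zero for $n'\geq q$ by~\eqref{eq:stable}. We conclude with (H4).
\end{proof}

\end{document}
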